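\documentclass[11pt]{article}

\title{Areas of embedded tori and strong closing lemmas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We determine which Hamiltonian isotopy classes of area-preserving diffeomorphisms of a closed surface have the strong closing property. They are the classes for which the nonzero symplectic areas of embedded tori in the mapping torus are bounded away from zero. This condition holds for the rational classes treated by Edtmair and Hutchings, and also for many irrational ones, such as pseudo-Anosov classes with arbitrary flux. Whenever it holds, we bound the period of the orbit created by a given perturbation. The leading term of the bound is sharp, and the second term is optimal up to a factor depending only on the genus. We also prove the $C^\infty$ closing property for all ``Liouville'' classes, which form a residual set in each isotopy class on each surface, including the torus.
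\end{abstract}

\section{Introduction}
\label{sec:intro}

Fix a closed connected surface $\Sigma$ of genus $g$ with an area form $\omega$ of total area $A$. Let $\phi$ be a diffeomorphism of $\Sigma$ with $\phi^*\omega=\omega$, and let $\Phi$ be its Hamiltonian isotopy class. The mapping torus
\[
Y=Y_\phi=[0,1]\times\Sigma/\sim,\qquad (1,x)\sim(0,\phi(x)),
\]
carries the vector field $X=\partial_t$ and the closed $2$-form $\omega_\phi$ induced by $\omega$. Up to diffeomorphism, the pair $(Y,[\omega_\phi])$ depends only on $\Phi$. One calls $\Phi$ {\em rational\/} if $[\omega_\phi]$ is a real multiple of an integral class.

\subsection{Closing lemmas}

By a {\em Hamiltonian\/} we mean a smooth function $H:[0,1]\times\Sigma\to\R$ which vanishes for $t$ near $0$ and $1$. Let $S_H\subset\Sigma$ be the projection of its support. Let $\varphi_H$ be its time-one map, with the convention $\omega(X_{H_t},\cdot)=dH_t$, and put $\phi_H=\phi\circ\varphi_H$.

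\begin{definition}
\begin{description}
\item{(a)} $\Phi$ has the {\em $C^\infty$ closing property\/} \cite{eh} if for each $\phi\in\Phi$ and each nonempty open set $\mc{U}\subset\Sigma$, there are arbitrarily $C^\infty$-small Hamiltonians $H$ with $S_H\subset\mc{U}$ such that $\phi_H$ has a periodic point in $\mc{U}$.
\item{(b)} $\Phi$ has the {\em strong closing property\/} \cite{irie} if for each $\phi\in\Phi$ and each nonzero Hamiltonian $H\ge0$, there is $\tau\in[0,1]$ such that $\phi_{\tau H}$ has a periodic point in $S_H$.
\end{description}
\end{definition}

Property (b) implies (a), which in turn implies that a $C^\infty$-generic element of $\Phi$ has dense periodic points \cite[Lem.\ 1.4]{eh}.

Asaoka and Irie \cite{ai} proved generic density for Hamiltonian diffeomorphisms. Edtmair and Hutchings \cite{eh} established (a), and implicitly (b), for rational classes satisfying a Floer-theoretic hypothesis, which was shown in \cite{cppz} to be automatic. Cristofaro-Gardiner, Prasad and Zhang \cite{cpz} treated rational classes independently. See \cite{irie} for a survey, and \cite{cep} for recent work on rational stable hypersurfaces. Some hypothesis is needed, because by Herman \cite[Annexe, Thm.\ 2.2]{herman} even (a) fails for Diophantine translations of $T^2$. Our first result identifies the correct hypothesis for (b).

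\begin{definition}
The {\em toral gap\/} of a class $\theta\in H^2(Y;\R)$ is
\[
\eta(\theta)=\inf\big\{|\theta(T)| \;\big|\; T\subset Y \mbox{ an embedded oriented torus},\ \theta(T)\neq0\big\}\in[0,\infty].
\]
We write $\eta(\Phi)=\eta([\omega_\phi])$, and we call $\int_T\omega_\phi$ the {\em area\/} of $T$.
\end{definition}

\begin{theorem}
\label{thm:strong}
(proved in \S\ref{sec:proofs})
A Hamiltonian isotopy class $\Phi$ has the strong closing property if and only if $\eta(\Phi)>0$.
\end{theorem}

\begin{example}
\label{ex:torus}
Rational classes have $\eta>0$. When $g=1$ the converse holds, because every primitive class in $H_2(Y;\Z)$ is represented by an embedded torus. Indeed, either $H_2(Y;\Z)$ is generated by the fiber, or $Y=T^3$, or $Y$ is a nontrivial circle bundle over $T^2$, in which case preimages of simple closed curves give all primitive classes.
\end{example}

\begin{example}
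When $g\ge2$, the nonzero areas of embedded tori are, up to sign, the nonzero fluxes through reducing curves of $\phi$; see Lemma~\ref{lem:tori}. This has the following consequences.
\begin{itemize}
\item If the mapping class of $\phi$ is pseudo-Anosov, then $\eta=\infty$.
\item If it is a product of nonzero powers of the Dehn twists along all the curves of a pants decomposition, then only finitely many areas occur, so $\eta>0$. The fluxes through these curves need not be commensurable.
\item If $\phi$ is isotopic to the identity, then $\eta>0$ exactly when the flux of $\phi$ in $H^1(\Sigma;\R)$ is a real multiple of an integral class.
\end{itemize}
In the first two cases every Hamiltonian isotopy class in the mapping class has the strong closing property, although almost none of them is rational when $b_1(Y)\ge2$.
\end{example}

The $C^\infty$ closing property extends further, to classes which are very well approximated by classes with a positive gap. Fix any norm on $H^2(Y;\R)$.

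\begin{definition}
\label{def:liouville}
$\Phi$ is {\em Liouville\/} if for every $N$ there is $\theta\in H^2(Y;\R)$ with $\theta([\Sigma])=A$ and $\eta(\theta)>0$ such that
\[
\|\theta-[\omega_\phi]\|\le\min(\eta(\theta),1/2)^N.
\]
\end{definition}

\begin{theorem}
\label{thm:liouville}
(proved in \S\ref{sec:liouville})
Every Liouville class has the $C^\infty$ closing property.
\end{theorem}

Since rational classes are dense, the Liouville classes contain a dense $G_\delta$ subset of the Hamiltonian isotopy classes in each mapping class. For example, on $\R^2/\Z^2$ the theorem covers the class of the translation by $b$ whenever, for every $N$, there are $p\in\Z^2$ and an integer $q\ge2$ with $|b-p/q|\le q^{-N}$. It also covers the class of $(x,y)\mapsto(x+y,y+b)$ for every Liouville number $b$. In particular (a) is strictly weaker than (b).

\begin{remark}
We do not obtain a complete classification for property (a). Our results do not decide it for classes which have $\eta=0$ and are not Liouville. Herman's examples are of this kind.
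\end{remark}

\subsection{Quantitative closing lemmas}

Following \cite{eh}, call a Hamiltonian $H\ge0$ {\em $(a,l)$-admissible\/} if $H\ge1$ on $I\times D$ for some interval $I$ of length $l>0$ and some disk $D$ of area $a>0$.

\begin{theorem}
\label{thm:quant}
(proved in \S\ref{sec:proofs})
There is a constant $C_g$, depending only on $g$, with the following property. Suppose that $\eta(\Phi)>0$. Let $\phi\in\Phi$, let $H$ be $(a,l)$-admissible, and let $0<\delta\le a/l$. Then there is $\tau\in[0,\delta]$ such that $\phi_{\tau H}$ has a periodic point in $S_H$ of period at most
\begin{equation}
\label{eqn:bound}
\frac{A}{l\delta}+C_g\left(1+\frac{A}{\eta(\Phi)}\right).
\end{equation}
\end{theorem}

For a rational class, the bound in \cite[Thm.\ 7.4]{eh} has the same leading term. Its second term can be as large as $d_0=\langle\Omega,[\Sigma]\rangle$, where $\Omega$ is an integral class positively proportional to $[\omega_\phi]$. (See also \cite{edtmair} for the Hamiltonian case.) One always has $A/\eta\le d_0$, and $A/\eta$ can be much smaller. For instance, in a pseudo-Anosov class the bound \eqref{eqn:bound} is $A/(l\delta)+C_g$, regardless of the flux and of the mapping class. Both terms in \eqref{eqn:bound} are needed; see Remark~\ref{rem:sharp}.

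\subsection{Background and motivation for the proofs}

The closing lemmas of \cite{eh,cpz} come from spectral invariants in periodic Floer homology (PFH). These are not directly useful for an irrational class, where the action spectrum can be dense and PFH can vanish. Instead we change the area form. Adding area along periodic orbits adds a positive combination of their homology classes to the Poincar\'e dual of $[\omega_\phi]$, and hardly changes the dynamics. This idea appears in work of Prasad \cite{prasad}, who blows up a fixed point in order to rescale a rotation vector, and in a related form in \cite{pp}; see also \cite{glp} for maps with rational rotation direction.

The main problem is to show that {\em every\/} $\phi\in\Phi$ has enough periodic orbits to reach a rational class in this way. We study the cone of asymptotic cycles of Schwartzman \cite{schwartzman}, Sullivan \cite{sullivan} and Fried \cite{fried}. If this cone is thin in an integral direction, then there is a circle-valued function on $Y$ which is almost monotone along the flow. We show that its level sets produce embedded tori of small area. When $\eta>0$ these areas must vanish, and the geometry of numbers then provides many lattice points in the cone. Finally, PFH realizes lattice points by periodic orbits, in the spirit of the theorem of Franks \cite{franks} on the torus.

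When $\eta=0$, our counterexamples are built from area-preserving flows along irrational foliations, which are the standard examples of maps with few periodic points; see \cite{lecalvez}. The contrast between Liouville and Diophantine classes parallels the one for invariant circles of twist maps \cite{mather}.

In \S\ref{sec:cycles} we state what we need from the rational case and explain how to add area along an invariant measure. In \S\ref{sec:key} we prove the key lemma on almost monotone functions, and in \S\ref{sec:lattice} we use it to find periodic orbits. Theorems~\ref{thm:strong} and \ref{thm:quant} are proved in \S\ref{sec:proofs}, and Theorem~\ref{thm:liouville} in \S\ref{sec:liouville}.

\section{Asymptotic cycles and the rational case}
\label{sec:cycles}

In \S\ref{sec:cycles}--\S\ref{sec:lattice} we assume that $g\ge2$.

\subsection{The input from PFH}

Orient $Y$ by $\op{vol}=dt\wedge\omega_\phi$. We regard the class of a closed $2$-form $\Omega$ as an element of $H_1(Y;\R)$, via $\xi([\Omega])=\int_Y\xi\wedge\Omega$ for $\xi\in H^1(Y;\R)$. Let $\Lambda\subset H_1(Y;\R)$ be the image of $H_1(Y;\Z)$, and let $\deg$ denote pairing with $[dt]$. Thus $\deg[\omega_\phi]=A$. Let $E$ be the vertical tangent bundle of $Y\to S^1$. Since $Y$ is parallelizable, $c_1(E)$ is even, and we set
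\[
\gamma=-\tfrac12\op{PD}(c_1(E))\in\Lambda,\qquad \deg\gamma=g-1.
\]

A {\em Hamiltonian structure\/} on $Y$ will mean a closed $2$-form $\Omega$ which is positive on the fibers. Its kernel is spanned by a vector field $X_\Omega$ with $dt(X_\Omega)=1$. The return map $\phi_\Omega$ of $X_\Omega$ to $\Sigma=\{0\}\times\Sigma$ preserves $\Omega|_\Sigma$, and the flow identifies the mapping torus of $\phi_\Omega$ with $(Y,\Omega)$. An {\em orbit set\/} is a finite sum of closed orbits of $X_\Omega$ with positive integer coefficients.

\begin{theorem}[\cite{eh,cpz,cppz}]
\label{thm:rational}
Let $\Omega$ be a Hamiltonian structure with $[\Omega]=\kappa\Gamma$, where $\kappa>0$, $\Gamma\in\Lambda$ and $\deg\Gamma\ge g$.
\begin{description}
\item{(a)} There is an orbit set with homology class $\Gamma+\gamma$.
\item{(b)} If $H$ is $(a,l)$-admissible with respect to $\Omega|_\Sigma$ and $\kappa<\delta l\le a$, then for some $\tau\in[0,\delta]$ the map $(\phi_\Omega)_{\tau H}$ has a periodic point in $S_H$ of period at most $\deg\Gamma+g-1$.
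\end{description}
\end{theorem}

To extract this statement from the references, note that an integral lift of $\Gamma+\gamma$ is monotone in the sense of \cite{eh}, with degree $d=\deg\Gamma+g-1>2g-2$. By \cite[Thm.\ 1]{cppz} and the Lee--Taubes isomorphism recalled there, PFH in this class contains a nonzero $U$-cyclic element. Now (a) follows from \cite[Prop.\ 4.6]{eh}. By \cite[Lem.\ 7.1]{eh}, the spectral gap in degree $d$ is at most $\deg[\Omega]/(d-g+1)=\kappa$. So (b) follows from \cite[Prop.\ 6.2]{eh}, applied to shrinking neighborhoods of $S_H$. We use no other Floer theory.

\subsection{The cone of asymptotic cycles}

A finite $X$-invariant measure $\mu$ on $Y$ has a homology class $[\mu]$, defined by $\xi([\mu])=\int\xi(X)\,d\mu$ for closed $1$-forms $\xi$. The classes of invariant probability measures form a compact convex subset $\mc{K}$ of $\{\deg=1\}$. The classes of all invariant measures form the closed convex cone $\mc{C}$ over $\mc{K}$. Taking $\mu=\op{vol}$ shows that $[\omega_\phi]\in\mc{C}$. The next two lemmas are standard \cite{schwartzman,sullivan,fried}.

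\begin{lemma}
\label{lem:cone}
\begin{description}
\item{(a)} If $k\in H^1(Y;\Z)$ and $k>c$ on $\mc{K}$, then there is a smooth map $\Theta:Y\to\R/\Z$ representing $k$ with $d\Theta(X)>c$.
\item{(b)} $\gamma\in\mc{C}$.
\end{description}
\end{lemma}

\begin{proof}
(a) Average a closed $1$-form representing $k$ along the flow for time $T$. For large $T$ the result is greater than $c$ on $X$ everywhere. Otherwise a limit of long orbit segments would give an invariant probability measure with $k([\mu])\le c$.

(b) If $k$ is integral and positive on $\mc{K}$, then (a) gives a fibration whose fiber $S$ is transverse to $X$. Hence $E|_S\simeq TS$, so $-2k(\gamma)=\chi(S)$. This is nonpositive because $Y$ is aspherical. Positive multiples of such $k$ are dense in the dual cone of $\mc{C}$, so $\gamma\in\mc{C}$.
\end{proof}

\begin{lemma}
\label{lem:smooth}
Let $\mu$ be a finite invariant measure and let $s>0$. There are closed $2$-forms $\nu_i$ with $[\nu_i]=[\mu]$, supported within distance $1/i$ of $\op{supp}\mu$, such that the forms $\Omega_i=s\omega_\phi+\nu_i$ are Hamiltonian structures and $X_{\Omega_i}\to X$ uniformly.
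\end{lemma}

\begin{proof}
Compose the flows of finitely many vector fields spanning $TY$. This gives diffeomorphisms $F_p$, for $p$ near $0$ in a Euclidean space, such that $F_0=\op{id}$ and each map $p\mapsto F_p(y)$ is a submersion. Average the closed currents $(F_p)_*(X\mu)$ against a smooth probability density concentrated near $p=0$. By the submersion property, the result is $Z\op{vol}$ for a smooth vector field $Z$. The form $\nu=\iota_Z\op{vol}$ is closed, has class $[\mu]$, and is supported near $\op{supp}\mu$.

Given $\epsilon>0$, the convex cone condition $|v-dt(v)X|\le\epsilon\,dt(v)$ holds for $v=(F_p)_*X$ when $p$ is small, and so it holds for $Z$. Since $s\omega_\phi+\nu=\iota_{sX+Z}\op{vol}$, the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:realize}
Suppose that $\Gamma\in\Lambda$ lies in $s[\omega_\phi]+\mc{C}$ for some $s>0$, and that $\deg\Gamma\ge g$. Then $\phi$ has an orbit set with homology class $\Gamma+\gamma$.
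\end{proposition}

\begin{proof}
Lemma~\ref{lem:smooth} gives $\Omega_i$ with $[\Omega_i]=\Gamma$, and Theorem~\ref{thm:rational}(a) gives orbit sets of $X_{\Omega_i}$ in the class $\Gamma+\gamma$. Their total period is fixed. By Arzel\`a--Ascoli, a subsequence converges to an orbit set of $X$ in the same class.
\end{proof}

\section{The key lemma}
\label{sec:key}

\subsection{Reducing curves}

A {\em curve\/} is an oriented simple closed curve, and it is {\em essential\/} if it does not bound a disk. Every map $T^2\to\Sigma$ has degree zero, so the signed area swept out by a homotopy between two curves does not depend on the homotopy. Disjoint isotopic essential curves cobound an embedded annulus. Hence:
\begin{equation}
\label{eqn:disjoint}
\mbox{the area between disjoint isotopic essential curves in $\Sigma$ is at most $A$.}
\end{equation}

Call an essential curve $c$ {\em reducing of period $n$\/} if $c,\phi(c),\ldots,\phi^{n-1}(c)$ are isotopic to pairwise disjoint, pairwise nonparallel curves, and $\phi^n(c)$ is isotopic to $c$ as an oriented curve. Its {\em flux\/} is the signed area swept out by a homotopy from $c$ to $\phi^n(c)$.

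\begin{lemma}
\label{lem:tori}
The flux of a reducing curve $c$ of period $n$ is, up to sign, the area of an embedded torus which meets $\Sigma$ in the homology class $\sum_{j=0}^{n-1}\phi_*^j[c]$. Conversely, every nonzero area of an embedded torus is, up to sign, the flux of a reducing curve.
\end{lemma}

\begin{proof}
Isotope $\phi$ to a map which cyclically permutes disjoint representatives $c_j$ of the curves $\phi^j(c)$. The suspension of these curves is an embedded torus. Its area is, up to sign, the sum of the areas swept out between $c_{j+1}$ and $\phi(c_j)$. This sum is the flux, since $\phi$ preserves area.

Conversely, a torus $T$ of nonzero area is homologically nontrivial, and hence incompressible since $Y$ is irreducible. By the theorem of Roussarie and Thurston \cite[Thm.\ 4]{thurston}, it is isotopic to a torus transverse to the fibers. Then $T$ is the suspension of essential curves which are cyclically permuted by a map isotopic to $\phi$. If two of them were parallel, then each would border an annular component of $\Sigma\setminus T$, and on one side only since $g\ge2$. These annuli would sweep out a region bounded by $T$, a contradiction.
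\end{proof}

\subsection{The complexity of a subsurface}

Let $\hat\Sigma$ be a covering space of $\Sigma$. Consider the abelian group generated by isotopy classes of essential curves in $\hat\Sigma$, with the relation that reversing the orientation changes the sign. A subsurface $R$ with compact boundary determines an element $\langle\partial R\rangle$ of this group, the sum of its essential boundary curves.

For an inessential curve $c$, put $\epsilon(c)=1$ if $c$ is oriented as the boundary of its disk, and $\epsilon(c)=-1$ otherwise. For compact $R$ define the integer
\[
e(R)=-\chi(R)+\sum_{c\subset\partial R\ \mathrm{inessential}}\epsilon(c).
\]
This is additive when $R$ is cut along curves in its interior.

\begin{lemma}
\label{lem:complexity}
We have $e(R)\ge0$, and if $e(R)=0$ then $\langle\partial R\rangle=0$.
\end{lemma}

\begin{proof}
We can assume that $R$ is connected. If some boundary curve has $\epsilon=1$, then $R$ is obtained from a disk by removing disks, so $e(R)=0$ and $\langle\partial R\rangle=0$. Otherwise, cap off the inessential boundary curves by their disks. The resulting subsurface $R'$ is not a disk, sphere or torus, and $e(R)=-\chi(R')$. This is nonnegative, and it vanishes only when $R'$ is an annulus.
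\end{proof}

\subsection{Almost monotone functions}

\begin{lemma}
\label{lem:key}
Suppose that $\eta=\eta(\Phi)>0$. Let $m=\lfloor A/\eta\rfloor+1$ and $L=(6g-6)m$. Let $k\in H^1(Y;\Z)$ satisfy
\[
k>-\frac{1}{(2g-1)L}\ \mbox{ on }\mc{K},\qquad k(\gamma)=0,\qquad |k([\omega_\phi])|<\eta.
\]
Then $k([\omega_\phi])=0$.
\end{lemma}

\begin{proof}
If $k|_\Sigma=0$, then $k$ is a multiple of $[dt]$, and $k(\gamma)=0$ forces $k=0$. So assume that $k|_\Sigma\neq0$. There are five steps.

{\em Step 1. Nested subsurfaces.\/} By Lemma~\ref{lem:cone}(a), represent $k$ by a map $\Theta$ with $d\Theta(X)>-1/((2g-1)L)$. Let
\[
\hat Y=\{(y,s)\in Y\times\R\mid\Theta(y)=s\bmod1\},
\]
let $\hat\Sigma\subset\hat Y$ be the preimage of $\Sigma$, and let $\hat\phi$ be the return map of the lifted flow. The function $s$ is proper on $\hat\Sigma$, and
\begin{equation}
\label{eqn:monotone}
s\circ\hat\phi>s-\frac{1}{(2g-1)L}.
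\end{equation}

Choose $s_0$ so that the numbers $s_j=s_0+j/(2g-1)$ are regular values of $s|_{\hat\Sigma}$. The subsurface $\{s_0\le s\le s_0+1\}$ is $\Sigma$ cut along a level set of $\Theta$, so it has $e=2g-2$. By Lemma~\ref{lem:complexity}, one of its $2g-1$ pieces $\{s_j\le s\le s_{j+1}\}$ has $e=0$. For this $j$, define subsurfaces of $\hat\Sigma$ by
\[
N=\{s\ge s_{j+1}\},\qquad N'=\{s\ge s_j\}.
\]
By \eqref{eqn:monotone},
\begin{equation}
\label{eqn:nested}
\hat\phi^i(N)\subset\op{int}N'\qquad(0\le i\le L).
\end{equation}
For $i=0,1$ let $Q_i$ be the closure of $N'\setminus\hat\phi^i(N)$. These are compact, and $e(Q_0)=0$.

{\em Step 2. The boundary is invariant up to isotopy.\/} The chain $Q_1-Q_0$, together with the suitably oriented flow cylinders $[0,1]\times\partial N$, is a $2$-cycle $Z$ in $\hat Y$. Up to sign, $Z$ is the boundary of the locally finite chain $[0,1]\times N$. This chain agrees with $\{s\ge s_{j+1}\}\subset\hat Y$ outside a compact set. Hence the projection of $Z$ to $Y$ represents $\pm\op{PD}(k)$.

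On the flow cylinders $\omega_\phi$ vanishes, and $E$ is trivialized by the tangent vectors to the curves. Evaluating $\omega_\phi$ and $c_1(E)$ on $Z$ therefore gives
\begin{equation}
\label{eqn:Z}
\op{area}(Q_1)-\op{area}(Q_0)=\pm k([\omega_\phi]),\qquad \chi(Q_1)-\chi(Q_0)=\mp2k(\gamma)=0.
\end{equation}
Inessential boundary curves contribute equally to $e(Q_0)$ and $e(Q_1)$, so $e(Q_1)=0$. By Lemma~\ref{lem:complexity},
\begin{equation}
\label{eqn:invariant}
\langle\partial N\rangle=\langle\partial N'\rangle=\langle\partial\hat\phi(N)\rangle.
\end{equation}

{\em Step 3. Positions.\/} No component of $\hat\Sigma$ is compact, so the lift of $\omega$ has a primitive $\lambda$. Call $x(c)=\int_c\lambda$ the {\em position\/} of a curve $c$.

Fix an essential isotopy class, and order the components of $\partial N$ parallel to it by position, measured using a common orientation. Consecutive ones cobound an annulus containing no other essential component of $\partial N$. A path across this annulus which avoids the disks bounded by inessential components shows that the boundary orientations of the two curves are opposite.

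It follows that $\langle\partial N\rangle=c_1+\cdots+c_r$, where the $c_i$ are pairwise nonparallel oriented classes. Moreover, if we orient the components of $\partial N$ parallel to $c_i$ like $c_i$, then the one of least position has its boundary orientation. From now on $c_i$ denotes this component.

By \eqref{eqn:invariant}, $\hat\phi$ permutes the isotopy classes of the $c_i$. For a cycle $\mc{O}$ of this permutation, of length $n$ and containing the curve $c$, put
\[
f_{\mc{O}}=x(\hat\phi^n(c))-x(c).
\]
The form $(\hat\phi^n)^*\lambda-\lambda$ is closed, so $\hat\phi^n$ changes the position of every curve isotopic to $c$ by $f_{\mc{O}}$. By Stokes' theorem,
\begin{equation}
\label{eqn:sum}
\op{area}(Q_0)-\op{area}(Q_1)=\int_{\partial N}(\hat\phi^*\lambda-\lambda)=\sum_{\mc{O}}f_{\mc{O}}.
\end{equation}

{\em Step 4.\/} We claim that $n\le6g-6$, and that either $f_{\mc{O}}=0$ or $|f_{\mc{O}}|\ge\eta$.

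Let $\bar c$ be the projection of $c$ to $\Sigma$. Each $\phi^i(\bar c)$ is isotopic to a component of a single level set of $\Theta|_\Sigma$. Disjoint essential curves represent at most $3g-3$ unoriented isotopy classes, so the oriented class of $\bar c$ has period $n_0\le6g-6$.

The curve $\hat\phi^{n_0}(c)$ is isotopic to the image of $c$ under a deck transformation $s\mapsto s+q$. If $q\neq0$, then since $\mc{O}$ is finite, $c$ is isotopic to a nontrivial deck translate of itself. This isotopy projects to a map $T^2\to\Sigma$ which pulls back $k$ nontrivially. But the image of $\pi_1(T^2)$ lies in the centralizer of $\bar c$, which is generated by $\bar c$, and $k(\bar c)=0$. Hence $q=0$ and $n=n_0$.

If no iterate of $\phi$ sends the class of $\bar c$ to its reverse, then $\bar c$ is reducing with flux $f_{\mc{O}}$, and the claim follows from Lemma~\ref{lem:tori}. Otherwise $n$ is even, and there is a homotopy cylinder $C$ with $\partial C=\phi^{n/2}(\bar c)+\bar c$. Then $\phi^{n/2}(C)-C$ is a homotopy of area zero from $\bar c$ to $\phi^n(\bar c)$, so $f_{\mc{O}}=0$.

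{\em Step 5.\/} We claim that $f_{\mc{O}}\le0$. Let $N''=\hat\phi^{mn}(N)$ and $c''=\hat\phi^{mn}(c)$. Then $c''$ has least position among the components of $\partial N''$ parallel to $c$, and $x(c'')=x(c)+mf_{\mc{O}}$. By \eqref{eqn:invariant} there is a component $c'$ of $\partial N'$ isotopic to $c$. Since $mn\le L$, it is disjoint from $N''$ by \eqref{eqn:nested}.

Suppose that $x(c')<x(c'')$. The annulus between these curves then has oriented boundary $c''-c'$, so it lies on the same side of $c''$ as $N''$ does. The component of $N''$ containing $c''$ cannot meet $c'$, so it is contained in this annulus. It must therefore have a second boundary curve which is essential in the annulus. That curve has smaller position than $c''$, a contradiction.

Thus $mf_{\mc{O}}\le x(c')-x(c)$. The curves $c$ and $c'$ project to disjoint curves in $\Sigma$, so \eqref{eqn:disjoint} gives $f_{\mc{O}}\le A/m<\eta$. By Step 4, $f_{\mc{O}}\le0$.

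Finally, \eqref{eqn:Z} and \eqref{eqn:sum} now give $\sum_{\mc{O}}|f_{\mc{O}}|=|k([\omega_\phi])|<\eta$. By Step 4 every $f_{\mc{O}}$ vanishes, and so does $k([\omega_\phi])$.
\end{proof}

\section{From the toral gap to periodic orbits}
\label{sec:lattice}

Assume that $\eta>0$ and write $\rho=1+A/\eta$. Below, $C$ denotes constants depending only on $g$.

We use Khinchine's flatness theorem; see \cite[Ch.\ VII]{barvinok}. It says that for each $n$ there is a constant $w_n$ such that if a compact convex set in $\R^n$ misses $\Z^n$, then some nonzero integral linear functional varies by at most $w_n$ on it.

\begin{lemma}
\label{lem:fat}
There are a subspace $V\subset H_1(Y;\R)$ containing $[\omega_\phi]$ and $\gamma$, and a compact convex set $Q\subset\mc{C}\cap V$ on which $\deg\le C\rho$, such that $v+Q$ meets $\Lambda$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $P$ be the convex hull of $\mc{K}\cup\{0\}$. It contains $u_1=[\omega_\phi]/A$, $u_2=\gamma/(g-1)$ and $u=(u_1+u_2)/3$. For $\xi\in H^1(Y;\R)$ put
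\[
p(\xi)=\xi(u)-\min_P\xi.
\]
This function is nonnegative, subadditive and positively homogeneous. Also $3p(\xi)$ is the sum of the three nonnegative numbers $\xi(v)-\min_P\xi$ for $v=0,u_1,u_2$. Consequently $\xi\ge-3p(\xi)$ on $\mc{K}$, and $|\xi(u_i)|\le3p(\xi)$.

Let $\epsilon_0=1/(4(2g-1)L)$, with $m$ and $L$ as in Lemma~\ref{lem:key}. Suppose that $k$ is integral and $p(k)\le\epsilon_0$. Then the integer $k(\gamma)$ has absolute value less than $1$, and $|k([\omega_\phi])|<A/m<\eta$. So Lemma~\ref{lem:key} applies, and $k$ vanishes on $u_1$ and $u_2$.

Let $b=b_1(Y)\le2g+1$ and $\epsilon_j=(b+1)^{-j}\epsilon_0$. Let $Z_j$ be the real span of the integral classes with $p\le\epsilon_j$. Then $Z_0\supset\cdots\supset Z_b$ and $\dim Z_0<b$, so $Z_j=Z_{j+1}$ for some $j<b$. Let $V$ be the annihilator of $Z_j$. It is spanned by lattice points and contains $u_1$ and $u_2$.

Every nonzero linear functional on $V$ which is integral on $\Lambda\cap V$ is the restriction of an integral class $k\notin Z_j$. We claim that for such $k$,
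\begin{equation}
\label{eqn:width}
k(u)-\min_{P\cap V}k=\inf_{z\in Z_j}p(k+z)\ge\epsilon_{j+1}.
\end{equation}
The equality is the minimax theorem for the function $(k+z)(u-v)$ of $z\in Z_j$ and $v\in P$. For the inequality, choose a basis $k_1,\ldots,k_r$ of $Z_j$ consisting of integral classes with $p(k_i)\le\epsilon_{j+1}$. If $z=\sum z_ik_i$ satisfied $p(k+z)<\epsilon_{j+1}$, then
\[
p\Big(k+\sum\lceil z_i\rceil k_i\Big)\le p(k+z)+\sum p(k_i)\le\epsilon_j.
\]
This would imply $k\in Z_j$, a contradiction.

By \eqref{eqn:width} and the flatness theorem, every translate in $V$ of
\[
Q=2w_{\dim V}\,\epsilon_b^{-1}(P\cap V)
\]
meets $\Lambda$. Since $\epsilon_b^{-1}\le C\rho$, we are done.
\end{proof}

\begin{proposition}
\label{prop:orbits}
For every $t>0$ there is $\Gamma\in\Lambda$ with $g\le\deg\Gamma\le tA+C\rho$, such that $\Gamma-t[\omega_\phi]$ is a nonnegative linear combination of the classes of finitely many periodic orbits of $\phi$, each of period at most $C\rho$.
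\end{proposition}

\begin{proof}
Take $V$ and $Q$ from Lemma~\ref{lem:fat}, and let $n=\dim V$. The lattice translates of $-Q$ cover $V$, so $Q$ has interior in $V$. Its centroid $q$ satisfies the classical inclusion $-(Q-q)\subset n(Q-q)$, that is, $(n+1)q-Q\subset nQ$. Put
\[
Q'=\frac gA[\omega_\phi]+(n+1)q+Q,\qquad \mc{L}=\Lambda\cap\left(\frac gA[\omega_\phi]+(n+2)Q\right).
\]
The set $\mc{L}$ is finite. By Proposition~\ref{prop:realize}, each element of $\mc{L}+\gamma$ is the class of an orbit set, whose total period is at most $C\rho$.

We claim that $Q'$ lies in the convex hull of $\mc{L}$. Given $y\in Q'$, choose $\Gamma_i\in\Lambda\cap(iy+Q)$ for each integer $i\ge0$. Then
\[
\Gamma_{i+1}-\Gamma_i\in\Lambda\cap(y+Q-Q)\subset\mc{L}.
\]
The averages $(\Gamma_i-\Gamma_0)/i$ converge to $y$, which proves the claim.

Now $t[\omega_\phi]+\gamma+Q'$ is a translate of $Q$ in $V$, and we take $\Gamma$ to be a lattice point in it.
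\end{proof}

\section{Proofs of the strong closing theorems}
\label{sec:proofs}

\subsection{Positive gap}

\begin{proof}[Proof of Theorem~\ref{thm:quant}.]
For $g=0$ this is \cite[Thm.\ 1.13]{eh}. For $g=1$, Example~\ref{ex:torus} shows that $[\omega_\phi]/\eta$ is integral, and we apply \cite[Thm.\ 1.15]{eh} with $d_0=A/\eta$. These results give a periodic point of period at most $A/(l\delta)+A/\eta$ in any neighborhood of $S_H$, and hence by compactness in $S_H$.

Let $g\ge2$. Apply Proposition~\ref{prop:orbits} with $t=1/(l\delta)+1/A$. If one of the resulting periodic orbits meets $S_H$, we can take $\tau=0$. Otherwise
\[
t^{-1}\Gamma=[\omega_\phi]+[\mu],
\]
where $\mu$ is an invariant measure whose support is disjoint from $[0,1]\times S_H$. Let $\Omega_i=\omega_\phi+\nu_i$ be given by Lemma~\ref{lem:smooth}.

For large $i$ we have $\Omega_i|_\Sigma=\omega$ near $S_H$. So $H$ is still $(a,l)$-admissible, and the maps $\varphi_{\tau H}$ are unchanged. Since $t^{-1}<l\delta$, Theorem~\ref{thm:rational}(b) gives $\tau_i\in[0,\delta]$ and a periodic point $x_i\in S_H$ of $\phi_{\Omega_i}\circ\varphi_{\tau_iH}$, whose period is at most
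\[
\deg\Gamma+g-1\le\frac{A}{l\delta}+C\rho+g.
\]
Pass to a subsequence along which the period is constant and $(\tau_i,x_i)$ converges to some $(\tau,x)$. Since $\phi_{\Omega_i}\to\phi$ uniformly, $x$ is the required periodic point of $\phi_{\tau H}$.
\end{proof}

\subsection{Zero gap}

For a closed $1$-form $\beta$ on $\Sigma$, let $f_\beta^s$ be the flow of the vector field $X_\beta$ with $\omega(X_\beta,\cdot)=\beta$, and write $f_\beta=f^1_\beta$. Recall that the flux of this isotopy is $[\beta]$, that flux is additive, and that symplectic isotopies with equal flux have Hamiltonian isotopic endpoints \cite[\S10.2]{ms}.

\begin{lemma}
\label{lem:normal}
Suppose that $\phi$ is isotopic to a diffeomorphism $\psi$ which preserves a compact subsurface $S$ and satisfies $\psi^n=\op{id}$ near $S$. Let $\omega_S$ be a positive $\psi$-invariant area form near $S$, with $\int_S\omega_S<A$ if $S\neq\Sigma$ and $\int_S\omega_S=A$ otherwise. After changing $\psi$ outside $S$, and moving $(\psi,S,\omega_S)$ by a diffeomorphism isotopic to the identity, we can arrange that:
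\begin{itemize}
\item $\omega=\omega_S$ on $S$, and $\psi^*\omega=\omega$.
\item There is a closed $1$-form $\beta$ with $\psi^*\beta=\beta$ on $S$, such that $\psi\circ f_{\beta'}\in\Phi$ for all $\beta'$ cohomologous to $\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\omega_S$ to an area form of total area $A$ which gives equal areas to components of $\Sigma\setminus S$ in the same $\psi$-orbit. By Moser's theorem we can isotope $\psi$ outside $S$ so that it preserves this form, and we can identify this form with $\omega$. By Moser's theorem again, $\psi^{-1}\phi$ is symplectically isotopic to the identity. So $\psi f_{\beta_0}\in\Phi$ for some closed $\beta_0$.

Let $\beta=\frac1n\sum_{j=0}^{n-1}(\psi^j)^*\beta_0$. Then $\beta=\beta_0+\xi-\psi^*\xi$ for a closed form $\xi$. Thus
\[
f_\xi^{-1}\psi f_{\beta_0}f_\xi=\psi f_{-\psi^*\xi}f_{\beta_0}f_\xi
\]
is Hamiltonian isotopic to $\psi f_\beta$. Moving everything by $f_\xi$ completes the proof.
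\end{proof}

In this situation, if $\psi$ cyclically permutes disjoint nonparallel essential curves $c_j\subset S$, then they are reducing with flux $\pm\sum_j\int_{c_j}\beta$.

\begin{proof}[Proof of Theorem~\ref{thm:strong}.]
Every nonzero $H\ge0$ has a positive multiple which is admissible. So if $\eta>0$, the strong closing property follows from Theorem~\ref{thm:quant} with $\delta$ small.

Suppose that $\eta=0$, so that $\Phi$ is not rational and $g\ge1$. Fix a smooth function $\sigma\ge0$, compactly supported in $(0,1)$, with integral $1$.

If $g=1$, then by \cite[Ex.\ 1.7]{eh}, in suitable coordinates $\Phi$ contains a map
\[
\phi(x,y)=(x+jy+b_1,\,y+b_2)
\]
with $j\in\Z$ and $b_2$ irrational. For $H=\sigma(t)h(y)$, each $\phi_{\tau H}$ still adds $b_2$ to $y$, so it has no periodic points. Assume from now on that $g\ge2$.

{\em Step 1. A periodic piece.\/} We use the Nielsen--Thurston classification \cite[Ch.\ 13]{fm}. Up to isotopy, a reducing curve either belongs to the canonical reduction system or lies in a periodic piece. By Lemma~\ref{lem:tori}, there is therefore an orbit $S$ of periodic pieces containing nonperipheral reducing curves with arbitrarily small nonzero flux. Choose $\psi$ isotopic to $\phi$ which acts on $S$ as an isometry, of finite order $n$, of a hyperbolic metric with geodesic boundary. Apply Lemma~\ref{lem:normal}.

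The quotient $\pi:S\to B=S/\psi$ is a branched cover of a compact connected oriented surface. Away from the branch points, $\beta$ descends to a closed form $\alpha$. Its periods around the branch points vanish, so it defines a class in $H^1(B;\R)$.

The geodesic representatives of the iterates of a reducing curve are disjoint and are permuted by $\psi$, preserving orientations. The group $\Z/n$ acts freely on their union. Indeed, an element fixing a point of an oriented geodesic is the identity on one component of $S$, and hence on all of them. So this union covers a simple closed curve $\bar c\subset B$ with degree $n$, and the flux is $\pm n\int_{\bar c}\alpha$.

Thus the nonzero periods of $\alpha$ on simple closed curves accumulate at $0$. It follows that the periods of $\alpha$ span a $\Q$-vector space of dimension at least two. It also follows that $B$ has positive genus, because simple closed curves in a compact planar surface represent only finitely many homology classes.

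{\em Step 2. An irrational handle.\/} We find curves $c_1,c_2\subset B$, meeting transversely once, whose periods are independent over $\Q$.

Start with any two curves meeting once. Their classes generate $H_1(B)$ together with the classes $z$ of loops outside the handle which they span. Sliding a foot of the handle along such a loop replaces $([c_1],[c_2])$ by $([c_1]+z,[c_2])$ or by $([c_1],[c_2]+z)$. After at most one slide, and possibly exchanging the curves, we have $\alpha(c_1)\neq0$. If $\alpha(c_2)\in\Q\,\alpha(c_1)$, then some $z$ has $\alpha(z)\notin\Q\,\alpha(c_1)$, and one more slide gives the required pair.

Let $B'\subset\op{int}B$ be a regular neighborhood of $c_1\cup c_2$ avoiding the branch points. Identify $B'$ with $T^2$ minus a small open disk. Then $\alpha|_{B'}$ is cohomologous to a linear form $\alpha_0$ of irrational slope.

Choose disjoint rectangles $Z_1,Z_2\subset T^2$ with coordinates $(x,y)$ in which $\alpha_0=dy$, such that the closure of the removed disk lies in $\op{int}Z_1$. Choose a function $G$ supported in $\op{int}Z_1$ such that $\alpha'=\alpha_0+dG$ vanishes near this closed disk. Choose a nonzero function $h\ge0$ supported in $\op{int}Z_2$ with $|\partial_yh|<1$.

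For $\tau\in[0,1]$, consider the oriented singular foliation defined by $\alpha'+\tau\,dh$. A leaf which enters $Z_1$ or $Z_2$ and later exits does so on the opposite side, at the same value of $y$. Since $\alpha_0$ has no closed leaves, no leaf meeting the complement of $Z_1\cup Z_2$ is closed. Also, $Z_2$ contains no singular point, and every leaf meeting $Z_2$ crosses it.

{\em Step 3. The Hamiltonian.\/} Choose $\beta'$ cohomologous to $\beta$ which equals $\pi^*\alpha'$ on $\pi^{-1}(B')$, and replace $\phi$ by $\psi f_{\beta'}\in\Phi$. Extend $\tilde h=h\circ\pi$ by zero to $\Sigma$. Put $r(t)=\int_0^t\sigma$ and
\[
H(t,x)=\sigma(t)\,\tilde h\big(f_{\beta'}^{r(t)}(x)\big).
\]
The composition of $f_{\beta'}^{r(t)}$ with the flow of $\tau H$ is generated by $\sigma(t)(\beta'+\tau\,d\tilde h)$. Therefore
\[
\phi_{\tau H}=\psi\circ f_{\beta'+\tau d\tilde h}.
\]
This map preserves $\pi^{-1}(B')$, where it covers the time-one map of a flow along the leaves of $\alpha'+\tau\,dh$. So its periodic points there project to singular points or to closed leaves.

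On the other hand, each point of $\pi(S_H)$ lies on a leaf of $\alpha'$ which meets $Z_2$. Its leaf for $\alpha'+\tau\,dh$ also meets $Z_2$, and so is not closed, by Step 2. Hence $\phi_{\tau H}$ has no periodic point in $S_H$ for any $\tau\in[0,1]$.
\end{proof}

\begin{remark}
\label{rem:sharp}
The coefficient of the first term in \eqref{eqn:bound} is sharp in every class. If $Na<A$, then after a Hamiltonian isotopy $\phi$ acts as rotation by $2\pi/N$ on a disk of area greater than $Na$. Take an $(a,l)$-admissible $H$ supported in one of the $N$ sectors, and let $\delta=a/l$. Every periodic point of $\phi_{\tau H}$ in $S_H$ has period at least $N$, and we can take $N\ge A/(l\delta)-1$. For the sphere this is \cite[Rmk.\ 1.14]{eh}.

The second term is optimal up to the factor $C_g$. Let $g\ge2$ and $a<A/(3g-3)$, and take a reducing curve of period $n\le3g-3$ and flux $f\neq0$. Apply Lemma~\ref{lem:normal} to $n$ annuli $\R/\Z\times[0,A'/n]$ around its iterates, where $A'<A$ is close to $A$ and $\psi$ preserves the coordinates $(x,y)$. We can take $\beta'=\pm(f/n)\,dx$ on each annulus. There is an $(a,l)$-admissible $H$ supported in the annuli which depends only on $t$ and $y$. For every $\tau$, each iteration of $(\psi f_{\beta'})_{\tau H}$ shifts $y$ by $\mp f/n$ until the orbit leaves the annuli. So every periodic point in $S_H$ has period at least $A'/|f|-1$.
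\end{remark}

\section{Liouville classes}
\label{sec:liouville}

The idea is to apply Theorem~\ref{thm:quant} to a nearby class, and then to replace the change of flux by a Hamiltonian perturbation which has the same effect on the resulting periodic orbit. Two lemmas allow us to localize this perturbation.

Let $g\ge1$, let $\mc{U}\subset\Sigma$ be an open disk, and let $W=\bigcup_{j\in\Z}\phi^j(\mc{U})$. The components of $W$ are permuted transitively and have equal area, so there are finitely many.

\begin{lemma}
\label{lem:localize}
Let $G_i$ be Hamiltonians tending to $0$ in $C^\infty$, supported over a fixed compact subset of $W$. For large $i$, the map $\phi_{G_i}$ is conjugate, by diffeomorphisms tending to the identity, to a map $\phi_{G_i'}$ with $S_{G_i'}\subset\mc{U}$ and $G_i'\to0$ in $C^\infty$.
\end{lemma}

\begin{proof}
The compact set lies in $\bigcup_{j=p}^q\phi^j(\mc{U})$ for some $p\le0\le q$. We use induction on $q-p$.

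Suppose that $q>0$. Multiplying $G_i$ by a fixed cutoff function gives a factorization $\varphi_{G_i}=h''h'$. Here $h'$ and $h''$ are generated by Hamiltonians tending to $0$, which for large $i$ are supported over fixed compact subsets of $\phi^q(\mc{U})$ and $\bigcup_{j=p}^{q-1}\phi^j(\mc{U})$ respectively. Conjugation by $h'$ takes $\phi h''h'$ to $\phi(\phi^{-1}h'\phi)h''$. This reduces $q$ by one.

If $p<0$, factor $\varphi_{G_i}=h'h''$ in the same way, with $h'$ supported in $\phi^p(\mc{U})$. Then $\phi h'h''$ is conjugate to $\phi h''(\phi h'\phi^{-1})$, which increases $p$ by one.
\end{proof}

Let $R\subset H_1(\Sigma;\R)$ be the image of $H_1(W;\R)$, and let $R^\perp$ be its orthogonal complement for the intersection form. Let $J=\op{Ker}(\phi_*-1)\subset H_1(\Sigma;\R)$.

\begin{lemma}
\label{lem:peripheral}
The space $J\cap R\cap R^\perp$ is spanned by classes $[T\cap\Sigma]$, where $T\subset Y$ is an embedded torus of area zero.
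\end{lemma}

\begin{proof}
We can assume that $J\cap R\cap R^\perp\neq0$. In particular each component of $W$ contains an essential loop.

Suppose that $g\ge2$. Consider compact subsurfaces $F\subset W$ with one component in each component of $W$, and let $\bar F$ be obtained by adding the complementary disks. An increasing sequence of connected incompressible subsurfaces of $\Sigma$ is eventually constant up to isotopy. So for $F$ large, $H_1(F;\R)$ maps onto $R$, and enlarging $F$ does not change the isotopy classes of the components of $\bar F$. Comparing $F$ and $\phi(F)$ with a larger subsurface shows that $\phi$ permutes the isotopy classes of the components of $\partial\bar F$.

These curves span $R\cap R^\perp$, which is the image of the radical of the intersection form of $F$. So $J\cap R\cap R^\perp$ is spanned by the sums over cycles of the permutation. Such a sum vanishes if an iterate of $\phi$ reverses one of the curves. Otherwise it comes from a reducing curve $c\subset\partial F$, say of period $n$ and flux $f$. For any $i$, choose $F'$ containing $F\cup\phi^{in}(F)$ in its interior. It has a boundary curve isotopic to $c$, which is disjoint from both $c$ and $\phi^{in}(c)$. By \eqref{eqn:disjoint}, $|if|\le2A$. Hence $f=0$, and Lemma~\ref{lem:tori} provides the torus.

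Suppose that $g=1$. Then $R$ is spanned by the class of an essential curve $c\subset W$ with $\phi_*[c]=[c]$. The component of $W$ containing $c$ is preserved by some $\phi^n$. It lifts homeomorphically to the cylinder cover associated with $c$, and some lift of $\phi^n$ preserves this lifted component. The iterates of the lift of $c$ are then trapped between two of its deck translates, so this lift of $\phi^n$ has zero flux through $c$. The time-$n$ flow cylinder over $c$, closed up by a homotopy in the cover, gives a class in $H_2(Y;\Z)$ of area zero which meets $\Sigma$ in $n[c]$. By Example~\ref{ex:torus}, it is a multiple of the class of an embedded torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}.]
We can assume that $g\ge1$ and that the given open set is a disk $\mc{U}$. Fix an $(a,l)$-admissible $H$ with $S_H\subset\mc{U}$, and fix $0<\delta\le a/l$. Take $\theta$ as in Definition~\ref{def:liouville} with $N$ large, and put
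\[
\epsilon=\|\theta-[\omega_\phi]\|,\qquad d=\left\lfloor\frac{A}{l\delta}+C_g\Big(1+\frac{A}{\eta(\theta)}\Big)\right\rfloor.
\]
Then for each fixed $r$,
\begin{equation}
\label{eqn:small}
d^r\epsilon\to0\quad\mbox{as }N\to\infty.
\end{equation}

{\em Step 1. Splitting the flux.\/} The class $\theta-[\omega_\phi]$ vanishes on the fiber. By the exact sequence of the mapping torus, it is represented by $\sigma(t)\beta\wedge dt$ for a closed $1$-form $\beta$ on $\Sigma$, with $\sigma$ as in \S\ref{sec:proofs}. The only constraint on $[\beta]$ is its restriction to $J$, which is given by
\[
\beta(Z\cap\Sigma)=\pm(\theta-[\omega_\phi])(Z),\qquad Z\in H_2(Y;\R).
\]
The return map of $\omega_\phi+\sigma(t)\beta\wedge dt$ is $\phi f_\beta$, so its class has toral gap $\eta(\theta)$.

Fix finitely many tori $T$ as in Lemma~\ref{lem:peripheral}. For large $N$ they satisfy $|\theta(T)|=O(\epsilon)<\eta(\theta)$, and hence $\theta(T)=0$. So the prescribed functional on $J$ vanishes on $J\cap R\cap R^\perp$, and we can choose $[\beta]$ to vanish on $R\cap R^\perp$. We can then write $[\beta]=[\beta_1]+[\beta_2]$, where $[\beta_1]$ vanishes on $R^\perp$ and $[\beta_2]$ vanishes on $R$. We make these choices linearly in $\theta-[\omega_\phi]$.

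The class $[\beta_1]$ is Poincar\'e dual to an element of $R$. So we can take $\beta_1$ in a fixed finite dimensional space of closed forms with compact support in $W$, with $\|\beta_1\|_{C^r}=O(\epsilon)$ for each $r$. Let $K\subset W$ be a compact neighborhood of $S_H$ and of the supports of these forms.

The form $\beta_2$ is exact on $W$. Subtracting the differential of a cut-off primitive, we can arrange that it vanishes on the compact set $K_d=\bigcup_{j=0}^d\phi^j(K)$. We need no bound on $\beta_2$, because \eqref{eqn:bound} is uniform over a Hamiltonian isotopy class. (Compare the use of quantitative closing lemmas on punctured surfaces in \cite{zhou}.)

{\em Step 2. A periodic orbit.\/} The map $\phi f_{\beta_2}f_{\beta_1}$ is Hamiltonian isotopic to $\phi f_\beta$. By Theorem~\ref{thm:quant}, for some $\tau\in[0,\delta]$ the map $\phi f_{\beta_2}f_{\beta_1}\varphi_{\tau H}$ has a periodic orbit $O$ of period at most $d$ which meets $S_H$. Since $f_{\beta_1}\varphi_{\tau H}$ is supported in $K$, induction along the orbit shows that $f_{\beta_2}$ is only applied to points of $K_d$, which it fixes. So $O$ is a periodic orbit of $\phi f_{\beta_1}\varphi_{\tau H}$.

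{\em Step 3. Removing the flux.\/} Fix a metric on $\Sigma$ and a small constant $c>0$ independent of $N$. Let $O'=\varphi_{\tau H}(O)$. Each component of the $3c/d$-neighborhood of $O'$ has diameter at most $6c$, so it lies in a small disk. On each component take a primitive of $\beta_1$ which vanishes somewhere. This primitive is identically zero if the component misses the support of $\beta_1$.

Multiply by a cutoff function which equals $1$ on the $c/d$-neighborhood of $O'$, is supported in the $2c/d$-neighborhood, and has $C^r$ norm $O(d^r)$. We obtain a function $G$ supported in $K$, such that $\|G\|_{C^r}=O(d^r\epsilon)$ and such that the differential of $G$ equals $\beta_1$ on the $c/d$-neighborhood of $O'$.

By \eqref{eqn:small}, for large $N$ the time-one trajectories of $X_{\beta_1}$ starting on $O'$ stay in this neighborhood. Hence $f_{dG}=f_{\beta_1}$ on $O'$, and $O$ is a periodic orbit of $\phi f_{dG}\varphi_{\tau H}$. Again by \eqref{eqn:small}, $G\to0$ in $C^\infty$ as $N\to\infty$.

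Now let $\delta\to0$, choosing $N$ large for each $\delta$. We obtain Hamiltonians $G_i\to0$ in $C^\infty$, supported over $K$, such that $\phi_{G_i}$ has a periodic point in the compact set $S_H\subset\mc{U}$. Lemma~\ref{lem:localize} completes the proof.
\end{proof}

\end{document}
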